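\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[The $L^2$ threshold for algebraic self-similar measures]{The $L^2$ threshold for algebraic self-similar measures and Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
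We show that a homogeneous self-similar measure on the line with algebraic parameters has a density in $L^p$ for some $p>2$ once its collision entropy exceeds its Lyapunov exponent. This threshold is sharp. In particular, the Bernoulli convolution $\nu_\lambda$ is absolutely continuous for every rational $\lambda\in(1/2,1)$, and its density is continuous when $\lambda>1/\sqrt2$.
\end{abstract}

\maketitle

\section{Introduction}

Kittle and Kogler \cite{KK26} recently showed that the density of an absolutely continuous self-similar measure always lies in some $L^p$ with $p>1$. From a quantitative form of this they obtained continuous densities for Bernoulli convolutions whose parameter is algebraic and very close to $1$ in terms of its degree and height. In this paper we treat all homogeneous self-similar measures on $\R$ with algebraic parameters. We reach an exponent $p>2$, without assuming absolute continuity, in a range of parameters that is optimal up to its boundary.

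Let $\lambda\in(0,1)$ and let $\mu=\sum_{i=1}^kp_i\delta_{a_i}$ be a probability measure on $\R$ with $k\ge2$ distinct \emph{digits} $a_i$ and weights $p_i>0$. Let $\zeta_0,\zeta_1,\ldots$ be independent with law $\mu$. The law $\nu$ of $\sum_{j\ge0}\zeta_j\lambda^j$ is the self-similar measure of the maps $x\mapsto\lambda x+a_i$ with weights $p_i$. Put
\[
 X_n=\sum_{j=0}^{n-1}\zeta_j\lambda^j\qquad\text{and}\qquad Q_n=\sum_x\Prob(X_n=x)^2 .
\]
As $Q_{n+m}\ge Q_nQ_m$, we may define the \emph{collision entropy} and the Lyapunov exponent by
\[
 h_2=\lim_{n\to\infty}-\frac1n\log Q_n\qquad\text{and}\qquad\chi=\log\lambda^{-1}.
\]
We write $\widehat\nu(\xi)=\int e^{2\pi i\xi x}\,d\nu(x)$.

\begin{theorem}\label{thm:main}
Suppose that $\lambda,a_1,\ldots,a_k$ are algebraic. If $h_2>\chi$, then $\widehat\nu\in L^s(\R)$ for some $s<2$, and hence $\nu$ is absolutely continuous with a density in $L^p(\R)$ for some $p>2$. If $h_2<\chi$, then $\nu$ does not have a density in $L^2(\R)$.
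\end{theorem}

We say that there are \emph{no exact overlaps} if $X_n$ takes $k^n$ distinct values for every $n$. In that case $h_2=-\log\sum_ip_i^2$, and the exponents can be made explicit.

\begin{corollary}\label{cor:free}
Suppose that $\lambda,a_1,\ldots,a_k$ are algebraic, that there are no exact overlaps and that $\lambda\ne1/k$. Then $\nu$ has a density in $L^2(\R)$ if and only if $\sum_ip_i^2<\lambda$. In that case $\widehat\nu\in L^s(\R)$ for every $s>2\chi/h_2$.
\end{corollary}

For equal weights the condition reads $k\lambda>1$. So for equal weights Corollary~\ref{cor:free} confirms, within its class of measures, the conjecture on absolute continuity stated in \cite[Conjecture~1.3]{KK25}. The assumption that the digits are algebraic cannot be dropped, by the examples of Simon and V\'ag\'o \cite{SV19}.

Our main application is to the Bernoulli convolution $\nu_\lambda$, which is the case $\mu=\frac12(\delta_{-1}+\delta_1)$; see \cite{PSS00} for background. Solomyak \cite{Sol95} proved that $\nu_\lambda$ has an $L^2$ density for almost every $\lambda\in(1/2,1)$ and a continuous density for almost every $\lambda\in(1/\sqrt2,1)$. Shmerkin \cite{Shm14,Shm19a} reduced the exceptional sets to Hausdorff dimension zero. These results do not decide any given parameter. We obtain both of Solomyak's ranges for all algebraic parameters without exact overlaps.

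\begin{theorem}\label{thm:bernoulli}
Let $\lambda\in(1/2,1)$ be algebraic and not a root of a nonzero polynomial with coefficients in $\{-1,0,1\}$. Then $\widehat{\nu_\lambda}\in L^s(\R)$ for every $s>2\log_2\lambda^{-1}$. In particular, $\nu_\lambda$ has a density in $L^2(\R)$, and the density is in $C_c(\R)$ if $\lambda>1/\sqrt2$.
\end{theorem}

The hypothesis holds whenever the algebraic number $\lambda$ is not a unit, and so for every rational $\lambda\in(1/2,1)$. For example, $\nu_{1-1/n}$ has a continuous density for all $n\ge4$, which was known for $n\ge588$ by \cite[Corollary~1.4]{KK26}. Also, $\nu_{2/3}$ has a density in $L^6$. To our knowledge even its absolute continuity was open.

Some arithmetic hypothesis is needed, since $\nu_\lambda$ is singular when $\lambda^{-1}\in(1,2)$ is a Pisot number \cite{Erd39} or, according to the recent preprint \cite{Ope26}, a quartic Salem number. For a general algebraic $\lambda$, write $d_\lambda$ for its degree and $M_\lambda$ for its Mahler measure. Garsia \cite{Gar62} proved absolute continuity when $M_\lambda=2$, Yu \cite{Yu22} proved continuity of the density for such $\lambda\ge1/\sqrt2$, and Kittle \cite{Kit24} treated parameters with $M_\lambda$ close to $2$. Varj\'u \cite{Var19} proved absolute continuity for $\lambda$ close to $1$ in terms of $M_\lambda$. His condition was weakened in \cite{KK25} to
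\begin{equation}\label{eq:KK25}
 1-\lambda<c\min\{\log M_\lambda,(\log\log M_\lambda)^{-2}\},
\end{equation}
where $c$ is an absolute constant, estimated there to be about $10^{-10}$. The continuous densities of \cite[Theorem~1.3]{KK26} require
\begin{equation}\label{eq:KK26}
 1-\lambda\le\left(\frac{\min\{1,\log M_\lambda\}}{1+d_\lambda+\log M_\lambda}\right)^3 .
\end{equation}
The next result needs no upper bound on either $d_\lambda$ or $M_\lambda$.

\begin{theorem}\label{thm:mahler}
Let $\lambda\in(1/2,1)$ be algebraic. If $\lambda>\min\{M_\lambda,2\}^{-3/4}$, then $\nu_\lambda$ has a density in $L^2(\R)$. If $\lambda>\min\{M_\lambda,2\}^{-3/8}$, then the density is in $C_c(\R)$.
\end{theorem}

Condition \eqref{eq:KK26} implies $\chi\le\frac19\min\{1,\log M_\lambda\}$, so it implies the second hypothesis of Theorem~\ref{thm:mahler}. By Smyth's bound \cite{Smy71}, that hypothesis also holds for every non-reciprocal algebraic $\lambda\in[0.9,1)$. Under Lehmer's conjecture it holds for all algebraic $\lambda$ sufficiently close to $1$.

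We comment on the proof of Theorem~\ref{thm:main}. Shmerkin's theorem on $L^q$ dimensions \cite{Shm19a,Shm19b} shows that $\int_{-R}^R|\widehat\nu|^2$ grows more slowly than any power of $R$. The usual way to pass from full dimension to a density is through power Fourier decay \cite{Shm14}, which is not known for our parameters. We argue instead that a divergent integral would produce a random frequency whose entropy is larger than its cost, the cost being essentially $-\log|\widehat\nu|^2$. We add up many independent copies of this frequency, dilated by random powers of $\lambda$. The costs nearly add. If the summands can nearly be recovered from the sum, then the entropies nearly add as well, and this forces power growth of the integral.

To recover the summands we predict when the orbit of each of them under multiplication by $\lambda^{-1}$ will next be far from the integers. The prediction step comes from the Erd\H{o}s--Kahane argument (see \cite{PSS00}). The Subspace Theorem shows that failed predictions carry little entropy. Our use of it follows the treatment of lacunary series by Corvaja and Zannier \cite{CZ02}, and the passage from orbits to such series goes back to Pisot. Related arithmetic arguments give logarithmic Fourier decay in \cite{BS14,VY22}, and Roth's theorem is applied to Fourier transforms of Bernoulli convolutions in \cite{Ngu26}. Sums of many shifts of one fixed configuration are used in \cite{CFMZ26} to bound $Q_n$ from below for quartic Salem parameters.

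\subsection*{What remains open}
It is natural to expect absolute continuity whenever the Shannon entropy rate of $X_n$ exceeds $\chi$, and an $L^q$ density whenever its R\'enyi entropy rate of order $q$ does. We prove the sharp statement only for $q=2$. We do not settle the boundary case $h_2=\chi$ in the presence of exact overlaps, and we do not treat transcendental $\lambda$.

\section{Proof of Theorem~\ref{thm:main}}

Throughout this section $\lambda$ and the digits are algebraic and $\theta=\lambda^{-1}$. An affine change of variables does not affect $h_2$, so we assume that $a_1=1$ and $a_k=0$. Let $\|x\|$ be the distance from $x$ to $\Z$ and put
\[
 |x|_*=\Big(\sum_{i=1}^{k-1}\|a_ix\|^2\Big)^{1/2}.
\]
Then $\|x\|\le|x|_*$ and $|x\pm y|_*\le|x|_*+|y|_*$. We call the parameters \emph{degenerate} if $\theta$ is an algebraic integer, all its other conjugates have modulus at most $1$, and all the digits lie in $\Q(\lambda)$.

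A \emph{cost function} is a function $\psi(x)=\Phi(a_1x,\ldots,a_{k-1}x)$, where $\Phi:\R^{k-1}\to\R$ is smooth, even and $\Z^{k-1}$-periodic with $\Phi(0)=0$, such that $\psi(x)\ge c_0|x|_*^2$ for some $c_0>0$ and all $x$. We write
\[
 \Psi_n(\xi)=\sum_{l=0}^{n-1}\psi(\lambda^l\xi),\qquad
 \Psi(\xi)=\sum_{l=0}^{\infty}\psi(\lambda^l\xi),\qquad
 Z_n=\sup_{y\in\R}\int_y^{y+\theta^n}e^{-\Psi_n(\xi)}\,d\xi .
\]
Most of this section is devoted to the following statement.

\begin{proposition}[From slow growth to integrability]\label{prop:key}
Suppose that the parameters are not degenerate and that $\psi$ is a cost function with $Z_n\le e^{o(n)}$. Then $\int_\R e^{-s\Psi(\xi)}\,d\xi<\infty$ for every $s>1$.
\end{proposition}

We deduce Theorem~\ref{thm:main} in Section~\ref{sec:deduction}. Section~\ref{sec:reduction} reduces Proposition~\ref{prop:key} to an entropy inequality, which is proved in Section~\ref{sec:superposition} after the preparations of Sections~\ref{sec:arithmetic} and~\ref{sec:prediction}.

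\subsection{Deduction of Theorem~\ref{thm:main}}\label{sec:deduction}

We use Shmerkin's theorem in the version that allows exact overlaps.

\begin{theorem}[{\cite[Corollary~4.5]{Shm19b}}]\label{thm:shmerkin}
Suppose that $\lambda$ and the digits are algebraic, and let $\mathcal D_r$ be the family of dyadic intervals of length $2^{-r}$. Then for every $q>1$,
\[
 \liminf_{r\to\infty}\frac{-\log\sum_{J\in\mathcal D_r}\nu(J)^q}{(q-1)r\log2}
 =\min\left\{1,\ \lim_{n\to\infty}\frac{-\log\sum_x\Prob(X_n=x)^q}{(q-1)n\chi}\right\}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\nu$ has a density $f\in L^2$, then
\begin{equation}\label{eq:refinement}
 f=\sum_x\Prob(X_n=x)\,\theta^nf(\theta^n(\,\cdot-x)).
\end{equation}
The terms are nonnegative, so $\|f\|_2^2\ge\theta^nQ_n\|f\|_2^2$ and $h_2\ge\chi$. This is the second assertion.

Now assume $h_2>\chi$. We first check that the parameters are not degenerate. If they were, then under the Minkowski embedding of $\Q(\lambda)$ the values of $\theta^{n-1}X_n$ would lie in a fixed lattice, with one coordinate $O(\theta^n)$ and the others $O(n)$. So $X_n$ would take $O(n^{d_\lambda}\theta^n)$ values, and Cauchy--Schwarz would give $h_2\le\chi$.

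Choose $\kappa\in(0,1)$ with $\log(1-\kappa+\kappa/Q_1)<h_2-\chi$ and put
\[
 \psi(x)=-\log\big(\kappa+(1-\kappa)|\widehat\mu(x)|^2\big).
\]
This is a cost function, because $a_k=0$ and
\[
 \psi(x)\ge(1-\kappa)(1-|\widehat\mu(x)|^2)=4(1-\kappa)\sum_{i<i'}p_ip_{i'}\sin^2\big(\pi(a_i-a_{i'})x\big).
\]
Let $(\zeta_j')$ be an independent copy of $(\zeta_j)$, and let the independent random set $A$ contain each $j\ge0$ independently with probability $1-\kappa$. Then $e^{-\Psi_n}$ is the Fourier transform of the law of
\[
 Y_n=\sum_{j\in A,\,j<n}(\zeta_j-\zeta_j')\lambda^j .
\]
Conditionally on $A$, the largest atom of $Y_n$ is at $0$, by Cauchy--Schwarz. Moreover $\Prob(Y_n=0\mid A)\,Q_1^{\#\{j<n\,:\,j\notin A\}}\le Q_n$. Averaging over $A$ gives, for large $n$,
\[
 \max_y\Prob(Y_n=y)\le(1-\kappa+\kappa/Q_1)^nQ_n\le\lambda^n .
\]
The law of $Y=\lim Y_n$ is a self-similar measure with ratio $\lambda$ and algebraic digits. For this measure the right-hand side in Theorem~\ref{thm:shmerkin} is therefore $1$ for every $q>1$. As $q$ is arbitrary, every interval of length $\delta$ has mass at most $\delta^{1-o(1)}$, uniformly as $\delta\to0$. Since $|Y-Y_n|=O(\lambda^n)$, we get $\Prob(|Y_n|\le\lambda^n)\le\lambda^ne^{o(n)}$.

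The function $\phi(x)=(\sin(\pi x)/\pi x)^2$ is at least $1/3$ on $[0,1/2]$, and its Fourier transform is $\max\{0,1-|x|\}$. Hence for every $y$,
\[
 \int_{y}^{y+\theta^n/2}e^{-\Psi_n}\,d\xi
 \le3\int_\R\phi(\lambda^n(\xi-y))\,\E[e^{2\pi i\xi Y_n}]\,d\xi
 \le3\theta^n\,\Prob(|Y_n|\le\lambda^n).
\]
So $Z_n\le e^{o(n)}$, and Proposition~\ref{prop:key} applies. The weighted AM--GM inequality gives $|\widehat\mu|^{2(1-\kappa)}\le e^{-\psi}$, and thus $|\widehat\nu|^{2(1-\kappa)}\le e^{-\Psi}$. Therefore $\widehat\nu\in L^s$ for every $s>2(1-\kappa)$. The statement about the density follows from the Hausdorff--Young inequality.
\end{proof}

\subsection{The reduction to an entropy inequality}\label{sec:reduction}

For $\tau\in[1/4,3/4]$ we round real numbers by
\[
 [z]=\lfloor z+\tau\rfloor .
\]
Then $|z-[z]|\le3/4$, and $[z]=K$ whenever $K$ is an integer with $|z-K|<1/4$. Given $\tau$ and $[z]$, there are at most $D=\lceil\theta\rceil+1$ possible values of $[\theta z]$.

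Let $\xi$ be a bounded real random variable, and let $\tau$ be independent of $\xi$ and uniform on $[1/4,3/4]$. With $H$ denoting Shannon entropy, define for $l\ge0$ and $n\ge1$
\begin{gather*}
 H_l=H\big([\lambda^l\xi]\ \big|\ \tau,[\lambda^{l+1}\xi],[\lambda^{l+2}\xi],\ldots\big),\qquad
 \psi_l=\E[\psi(\lambda^l\xi)],\\
 \cE_n=n^{-1/2}+\sum_{l=n}^{4n}\E\big[|\lambda^l\xi|_*^2\big].
\end{gather*}
Finally let $\Lambda(x)=\max\{0,1-|x-3|\}$.

\begin{proposition}[Entropy is bounded by cost]\label{prop:entropy}
Under the hypotheses of Proposition~\ref{prop:key}, for every $\eps>0$ there is $n_0$ such that for all $n\ge n_0$ and all bounded random variables $\xi$,
\begin{equation}\label{eq:entropy}
 \sum_{l}\Lambda(l/n)\,(H_l-\psi_l)\le\eps\,\cE_n .
\end{equation}
\end{proposition}

The bound $Z_n\le e^{o(n)}$ alone gives \eqref{eq:entropy} with an error $o(n)$. The content of Proposition~\ref{prop:entropy} is that the error is small compared with $\cE_n$, which may be far less than $n$.

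\begin{proof}[Proof of Proposition~\ref{prop:key}]
Fix $s>1$ and let $\eps>0$ be small. Divide \eqref{eq:entropy} by $n$ and sum over $n\ge n_0$. All series converge since $\xi$ is bounded. The coefficient of $H_l-\psi_l$ is a Riemann sum, and
\[
 \sum_{n\ge n_0}\frac{\Lambda(l/n)}n\longrightarrow\Omega:=\int_2^4\Lambda(x)\,\frac{dx}x>0\qquad\text{as }l\to\infty .
\]
We have $0\le H_l\le\log D$ and $0\le\psi_l\le\sup\psi$. So the finitely many $l$ whose coefficient differs from $\Omega$ by more than $\eps$ contribute a bounded amount. On the right-hand side we use $\sum_{l/4\le n\le l}n^{-1}\le4$ and $\sum n^{-3/2}<\infty$. This gives
\[
 (\Omega-\eps)\sum_lH_l\le(\Omega+\eps+4\eps/c_0)\sum_l\psi_l+C_\eps ,
\]
with $C_\eps$ independent of $\xi$. By the chain rule, $H([\xi]\mid\tau)\le\sum_lH_l$. Taking $\eps$ small in terms of $s$, we find a constant $C_s$ such that
\begin{equation}\label{eq:global}
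 H([\xi]\mid\tau)\le s\,\E[\Psi(\xi)]+C_s
\end{equation}
for every bounded random variable $\xi$.

Let $I_R=\int_{-R}^Re^{-s\Psi}$ and let $\xi$ have density $e^{-s\Psi}/I_R$ on $[-R,R]$. Its differential entropy is $s\,\E[\Psi(\xi)]+\log I_R$. This is at most $H([\xi]\mid\tau)$, because a density on an interval of length one has nonpositive differential entropy. So \eqref{eq:global} gives $\log I_R\le C_s$ for every $R$.
\end{proof}

\subsection{Arithmetic input}\label{sec:arithmetic}

From now on the parameters are not degenerate. For a number field $\K$ we normalize the absolute values $|\cdot|_v$ as in \cite{BG06}, so that the product formula holds. The height of a nonzero $x\in\K^N$ is $\mathcal H(x)=\prod_v\max_l|x_l|_v$.

\begin{theorem}[Subspace Theorem, {\cite[Corollary~7.2.5]{BG06}}]\label{thm:subspace}
Let $\cS$ be a finite set of places of $\K$ containing the archimedean ones, and let $\delta>0$. For each $v\in\cS$ let $L_{v,1},\ldots,L_{v,N}$ be linearly independent linear forms in $N$ variables over $\K$. Then the nonzero vectors $x$ of $\cS$-integers with
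\[
 \prod_{v\in\cS}\prod_{l=1}^N|L_{v,l}(x)|_v<\mathcal H(x)^{-\delta}
\]
lie in finitely many proper linear subspaces of $\K^N$.
\end{theorem}

Here $N\ge2$. We also use the case $N=1$ with $L_{v,1}(x)=x$, where the product formula shows that there are no solutions.

\begin{lemma}[Orbits are not lacunary]\label{lem:cover}
There are $\rho\in(0,\lambda/8]$ and $c\in(0,1)$ with the following property. For every $N$ there is $\ell_0(N)$ such that for all integers $\ell\ge\ell_0(N)$ and all real $u$ with $\lambda/16\le|u|\le2$, the set
\[
 B(u,\ell)=\{0\le j<\ell:|\theta^ju|_*>2\rho\}
\]
cannot be covered by $N$ or fewer intervals of integers of total cardinality at most $c\ell$.
\end{lemma}

It is essential that $c$ does not depend on $N$.

\begin{proof}
Let $P(z)=\sum_iP_iz^i$ be the minimal polynomial of $\lambda$ over $\Z$. Choose $\rho\le\lambda/8$ with $2\rho\sum_i|P_i|<1$. For real $x$ write $\theta^jx=k_j+e_j$ with $k_j\in\Z$ and $|e_j|\le1/2$, and consider the power series
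\begin{equation}\label{eq:series}
 F_x(z)=P(z)\sum_{j\ge0}k_jz^j=x\,\frac{P(z)}{1-\theta z}-P(z)\sum_{j\ge0}e_jz^j .
\end{equation}
Here $P(z)/(1-\theta z)$ is a polynomial of degree $d_\lambda-1$. So the coefficients of $F_x$ are integers, and they are uniformly bounded for bounded $x$. For $j\ge d_\lambda$ the $j$th coefficient vanishes if $|e_{j-d_\lambda}|,\ldots,|e_j|\le2\rho$. In $\R$ we have $F_x(\lambda)=-\lambda P'(\lambda)x$.

We now choose a number field $\K\ni\lambda$, a place $w$ with $|\lambda|_w<1$ and an embedding $\iota:\K\to\mathbb C$ fixing $\lambda$, all independent of $u$, together with a series $G(z)=\sum G_jz^j$ depending on $u$. There are two cases.

Suppose first that $\theta$ is not an algebraic integer, or that it has another conjugate of modulus greater than $1$. Then $\K=\Q(\lambda)$ has a place $w$ with $|\lambda|_w<1$, different from the given real place. Let $\iota$ be the inclusion and $G=F_u$. Then $G(\lambda)=0$ in the completion $\K_w$. This follows from the first expression in \eqref{eq:series} if $w$ is finite, and from the second if $w$ is archimedean.

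Otherwise some digit $a$ is not in $\Q(\lambda)$. Let $\K=\Q(\lambda,a)\subset\R$, let $w$ be the given real place, and let $\iota$ fix $\lambda$ and move $a$. Put $G=aF_u-F_{au}$. Again $G(\lambda)=0$ in $\K_w$, while $\sum_j\iota(G_j)\lambda^j=-\lambda P'(\lambda)(\iota(a)-a)u$.

In both cases the $G_j$ lie in a finite set $\mathcal B\subset\K$ that does not depend on $u$. For large $\ell$, the number $\Sigma=\sum_{j<\ell}G_j\lambda^j\in\K$ satisfies
\begin{equation}\label{eq:two-places}
 |\Sigma|_w\le C_1|\lambda|_w^\ell\qquad\text{and}\qquad|\iota(\Sigma)|\ge C_1^{-1},
\end{equation}
with $C_1$ independent of $u$ and $\ell$.

Let $\cS$ be a finite set of places containing $w$ and the archimedean places, such that $\lambda$ is an $\cS$-unit and $\mathcal B$ consists of $\cS$-integers. For each $v\in\cS$ there is $A_v\ge1$ such that $|\sum_{j<r}b_j\lambda^j|_v\le A_v^r$ for all $r\ge1$ and $b_j\in\mathcal B\cup\{0\}$. Put $A=\prod_{v\in\cS}A_v$ and choose $c\in(0,1)$ with
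\begin{equation}\label{eq:c}
 A^{3c}|\lambda|_w^{1/2}<1 .
\end{equation}

Suppose that the lemma fails for some $N$ along a sequence of pairs $(u,\ell)$ with $\ell\to\infty$. Then $\{j<\ell:G_j\ne0\}$ is covered by at most $N+1$ disjoint intervals $I_l\subset[0,\ell)$, of total cardinality at most $c\ell+(N+1)d_\lambda$. Passing to a subsequence, we may assume that this total is at most $2c\ell$ and that the number of intervals is constant. Put $x_l=\sum_{j\in I_l}G_j\lambda^j$ and $m_l=\min I_l$. Then $\Sigma=\sum_lx_l$ and
\begin{equation}\label{eq:blocks}
 |x_l|_v\le|\lambda|_v^{m_l}A_v^{\#I_l}\quad(v\in\cS),\qquad|\iota(x_l)|=O(\lambda^{m_l}).
\end{equation}

Choose a set of indices $\cL$ of least cardinality such that, for some fixed $\alpha_l\in\K$, the identity $\Sigma=\sum_{l\in\cL}\alpha_lx_l$ holds for infinitely many terms of the sequence. Keep only those terms. By minimality the $\alpha_l$ are nonzero. Also no proper subspace contains the vector $x=(x_l)_{l\in\cL}$ for infinitely many terms, since otherwise one variable could be eliminated. By the second estimates in \eqref{eq:two-places} and \eqref{eq:blocks}, $x\ne0$ and, along a further subsequence, there is a fixed $l_0\in\cL$ with $m_{l_0}\le\ell/2$.

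We apply Theorem~\ref{thm:subspace} to $x$. Take the coordinate forms at every place, except that at $w$ the form $x_{l_0}$ is replaced by $\alpha_{l_0}^{-1}\sum_l\alpha_lx_l$. Using $\prod_{v\in\cS}|\lambda|_v=1$, \eqref{eq:two-places} and \eqref{eq:blocks}, the double product is at most
\[
 |\alpha_{l_0}^{-1}\Sigma|_w\,|\lambda|_w^{-m_{l_0}}A^{2c\ell}=O\big(|\lambda|_w^{\ell/2}A^{2c\ell}\big).
\]
Since $\mathcal H(x)\le A^\ell$, \eqref{eq:c} shows that this is less than $\mathcal H(x)^{-c}$ for large $\ell$. So some proper subspace contains $x$ for infinitely many terms, a contradiction.
\end{proof}

\subsection{Predicting an orbit}\label{sec:prediction}

Fix $\rho$ and $c$ as in Lemma~\ref{lem:cover}. In this subsection $n\ge1$ and $\tau\in[1/4,3/4]$ are arbitrary. The \emph{exit time} of $z\in\R$ is
\[
 d(z)=\min\big(\{i\ge0:|\theta^iz|_*>\rho\}\cup\{n\}\big).
\]
For each integer $K$ choose a point $y(K)\in[K-\rho,K+\rho]$ at which $d$ is largest, and put $g(K)=d(y(K))$. We regard $y([z])$ as a prediction of $z$, and $g([z])$ as a prediction of its exit time.

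\begin{lemma}[Accuracy of the prediction]\label{lem:prediction}
For every $z\in\R$ we have $g([z])\ge d(z)$ and $|z-y([z])|\le\lambda^{d(z)}$.
\end{lemma}

\begin{proof}
If $d(z)=0$, this holds because $3/4+\rho\le1$. Otherwise $|z-[z]|\le\rho$, so $g([z])\ge d(z)$ by definition. Then $u=z-y([z])$ satisfies $|u|\le2\rho$ and $\|\theta^iu\|\le2\rho$ for $0\le i<d(z)$. As $2\rho\theta\le1/4$, induction gives $|\theta^iu|\le2\rho$ for these $i$. Taking $i=d(z)-1$ proves the lemma.
\end{proof}

We say that $z$ \emph{deviates} if $|z-y([z])|\ge\lambda/8$. Observe that
\begin{equation}\label{eq:default}
 g([z])\ge2\ \text{ and $z$ does not deviate}\quad\Longrightarrow\quad[\theta z]=[\theta y([z])].
\end{equation}
Indeed, $\theta y([z])$ is then within $\rho\le1/8$ of an integer, and it is at distance less than $1/8$ from $\theta z$.

The next lemma says that an orbit rarely deviates long before its predicted exit time.

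\begin{lemma}[Early deviations are rare]\label{lem:deviations}
For every $\eps>0$ the following holds for all $m$ sufficiently large in terms of $\eps$, uniformly in $n$ and $\tau$. Let $z_0\in\R$, $z_j=\theta^jz_0$ and $U=\{0\le j<2n:|z_j|_*>\rho\}$. Let $J$ be the set of $0\le j<n$ such that $z_j$ deviates and $g([z_j])>m$. Then
\[
 \sum_{j\in J}\log g([z_j])\le\eps\,\#U .
\]
\end{lemma}

\begin{proof}
Let $t$ be a large integer with $c2^t>2$, and choose $r_0\ge t$ with $2^{r_0}\ge\ell_0(2^t)$. For $r\ge r_0$ let $J_r$ be the set of $0\le j<n$ such that $z_j$ deviates and $g([z_j])\ge2^r$. It is empty if $2^r>n$. Write $y_j=y([z_j])$.

We first show that $J_r$ is well separated. Choose an integer $m_0$ with $\lambda^{m_0}\le\lambda/16$. Suppose that $j,j'\in J_r$ satisfy $m_0\le j'-j\le c2^r$, and put $u=\lambda^{j'-j}y_{j'}-y_j$. By Lemma~\ref{lem:prediction},
\[
 |u-(z_j-y_j)|=\lambda^{j'-j}|y_{j'}-z_{j'}|\le\lambda/16,
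\]
so $\lambda/16\le|u|\le2$. For $j'-j\le i<2^r$ we have $|\theta^iu|_*\le2\rho$, since both $y_j$ and $y_{j'}$ have exit time at least $2^r$. Thus $B(u,2^r)\subset[0,j'-j)$, contrary to Lemma~\ref{lem:cover}. So every interval of length $c2^r$ contains at most $m_0$ points of $J_r$. Hence there is a $2^{r+1}$-separated set $J_r'\subset J_r$ with $\#J_r\le C_2\#J_r'$, where $C_2$ depends only on $m_0$ and $c$.

Next let $j\in J_r$ and $u=z_j-y_j$. Then $\lambda/8\le|u|\le1$, and $j+B(u,2^r)\subset U$ by the triangle inequality. By Lemma~\ref{lem:cover}, the set $U\cap[j,j+2^r)$ therefore meets more than $c2^t$ dyadic intervals of length $2^{r-t}$. It meets at most two dyadic intervals of length $2^r$, and these are different for different $j\in J'_r$. If $\mathcal N_r$ denotes the number of dyadic intervals of length $2^r$ that meet $U$, it follows that
\[
 \mathcal N_{r-t}-\mathcal N_r\ge(c2^t-2)\,\#J_r' .
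\]
The left-hand side telescopes in $r$, and $\mathcal N_r\le\#U$. So
\[
 \sum_{r\ge r_0}\#J_r\le\frac{C_2t}{c2^t-2}\,\#U\le\frac\eps2\,\#U
\]
if $t$ was chosen large enough. Finally, if $m\ge4^{r_0}$, each $j\in J$ belongs to $J_r$ for at least $\frac12\log g([z_j])$ values of $r\ge r_0$. The lemma follows.
\end{proof}

\subsection{Superposition of random frequencies}\label{sec:superposition}

In this subsection $C$ denotes constants that depend only on $\lambda$, the digits and $\Phi$. We first record that costs nearly add under random signs.

\begin{lemma}[Cost of a random sum]\label{lem:signs}
Let $x_1,\ldots,x_L\in\R$ and let $\sigma_1,\ldots,\sigma_L$ be independent uniform signs. Then
\[
 \E\Big[\psi\Big(\sum_i\sigma_ix_i\Big)\Big]\le\sum_i\psi(x_i)+C\sum_{i<i'}|x_i|_*^2|x_{i'}|_*^2 .
\]
\end{lemma}

\begin{proof}
The function $R(u,v)=\frac12(\Phi(u+v)+\Phi(u-v))-\Phi(u)-\Phi(v)$ has bounded fourth derivatives. It is even in $u$ and in $v$ separately, and it vanishes when $u=0$ or $v=0$. Taylor's formula in $u$ and then in $v$ gives $|R(u,v)|\le C|u|^2|v|^2$ for all $u,v\in\R^{k-1}$.

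Let $v_i\in[-1/2,1/2]^{k-1}$ be congruent to $(a_1x_i,\ldots,a_{k-1}x_i)$ modulo $\Z^{k-1}$, so that $|v_i|=|x_i|_*$. With $W=\sum_{i<L}\sigma_iv_i$ we have
\[
 \E[\Phi(W+\sigma_Lv_L)]=\E[\Phi(W)]+\Phi(v_L)+\E[R(W,v_L)]
\]
and $\E[|W|^2]=\sum_{i<L}|v_i|^2$. The lemma follows by induction on $L$.
\end{proof}

We will twice use Gibbs' inequality: if $V$ is a discrete random variable and $\pi$ is a $\cG$-measurable vector of nonnegative weights with sum at most $1$, then
\begin{equation}\label{eq:gibbs}
 H(V\mid\cG)\le\E[-\log\pi(V)].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
We may assume $\eps<1$, and it suffices to prove \eqref{eq:entropy} with $C\eps$ in place of $\eps$. Choose an integer $m\ge\max\{D,1/\eps\}$ for which Lemma~\ref{lem:deviations} holds, and put $\eta=\eps/m^2$. Below, $n>m$ is large in terms of $\eps$, $m$ and the sequence $(Z_n)$, but independently of $\xi$. Write $\cE=\cE_n$ and $L=\lceil\eta n/\cE\rceil$. Then
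\begin{equation}\label{eq:L}
 (L-1)\cE\le\eta n\le L\cE\qquad\text{and}\qquad L\le n^{3/2}+1 .
\end{equation}

For $1\le i\le L$ let $\xi_i$ be a copy of $\xi$, let $t_i$ be uniform on $\{3n+1,\ldots,4n\}$, and let $\sigma_i$ be a uniform sign. All these variables and $\tau$ are independent. For $j\in\Z$ define
\[
 z_{i,j}=\lambda^{t_i-j}\xi_i,\qquad K_{i,j}=[z_{i,j}],\qquad
 S=\sum_{i=1}^L\sigma_iz_{i,n},\qquad T=\lfloor S/\eta\rfloor .
\]
Let $\cG_j$ be the $\sigma$-algebra generated by $\tau$, all the $t_i$ and $\sigma_i$, and all $K_{i,j'}$ with $j'\le j$. Averaging over $t_i$ gives
\begin{equation}\label{eq:spread}
 \E\big[|z_{i,j}|_*^2\big]\le\cE/n\qquad(0\le j<2n).
\end{equation}

Let $\mathbf K$ be the array of all $K_{i,j}$ with $1\le j\le n$. The number of pairs $(t,j)$ with $3n<t\le4n$, $1\le j\le n$ and $t-j=l$ is $n\Lambda(l/n)$. Hence, by independence and the chain rule,
\begin{equation}\label{eq:split}
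 L\sum_l\Lambda(l/n)H_l=H(\mathbf K\mid\cG_0)\le H(T\mid\cG_0)+H(\mathbf K\mid\cG_0,T).
\end{equation}
We bound the two terms on the right in turn.

\smallskip
\emph{Step 1: the entropy of the sum.} Given $\cG_0$, each $z_{i,0}$ lies in a known interval of length $1$. So $S$ lies in a known interval of length $L\theta^n$. To each cell $[\eta b,\eta b+\eta)$, $b\in\Z$, that meets this interval we assign the weight
\[
 \pi(b)=\frac1{(L+2)Z_n}\int_{\eta b}^{\eta b+\eta}e^{-\Psi_n}.
\]
These weights sum to at most $1$. The function $\Psi_n$ is $C$-Lipschitz, so \eqref{eq:gibbs} gives
\[
 H(T\mid\cG_0)\le\E[\Psi_n(S)]+C+\log\frac{(L+2)Z_n}\eta\le\E[\Psi_n(S)]+\eps\eta n
\]
for large $n$, by \eqref{eq:L} and the hypothesis on $Z_n$. We have $\Psi_n(S)=\sum_{j=1}^n\psi(\sum_i\sigma_iz_{i,j})$. So by Lemma~\ref{lem:signs}, independence and \eqref{eq:spread},
\[
 \E[\Psi_n(S)]\le L\sum_l\Lambda(l/n)\psi_l+CnL(L-1)(\cE/n)^2 .
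\]
Using \eqref{eq:L} in both error terms, we obtain
\begin{equation}\label{eq:step1}
 H(T\mid\cG_0)\le L\sum_l\Lambda(l/n)\psi_l+C\eps L\cE .
\end{equation}

\smallskip
\emph{Step 2: recovering the summands.} By the chain rule and subadditivity,
\begin{equation}\label{eq:chain}
 H(\mathbf K\mid\cG_0,T)\le\sum_{i=1}^L\sum_{j=0}^{n-1}H(K_{i,j+1}\mid\cG_j,T).
\end{equation}
For $0\le j<n$ write $d_{i,j}=d(z_{i,j})$, $g_{i,j}=g(K_{i,j})$ and $y_{i,j}=y(K_{i,j})$. By \eqref{eq:spread} and Markov's inequality,
\begin{equation}\label{eq:exit}
 \Prob(d_{i,j}=b)\le\Prob(|z_{i,j+b}|_*>\rho)\le C\cE/n\qquad(0\le b<n).
\end{equation}
Subtracting from the sum the predictions of all summands but the $i$th, we form
\[
 \tilde z_{i,j}=\sigma_i\Big(\lambda^{n-j}\eta T-\sum_{i'\ne i}\sigma_{i'}y_{i',j}\Big).
\]
By Lemma~\ref{lem:prediction},
\[
 |\tilde z_{i,j}-z_{i,j}|\le\Delta_{i,j}:=\eta+\sum_{i'\ne i}\lambda^{d_{i',j}} .
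\]
The three variables $\tau$, $z_{i,j}$ and $\Delta_{i,j}$ are independent. For large $n$ we have $\lambda^n\le n^{-3/2}\le\cE/n$, so \eqref{eq:exit} and \eqref{eq:L} give $\E[\Delta_{i,j}]\le C\eta$.

We now guess $K_{i,j+1}=[\theta z_{i,j}]$ from $\cG_j$ and $T$. The guess is
\[
 [\theta y_{i,j}]\quad\text{if }g_{i,j}>m,\qquad\qquad[\theta\tilde z_{i,j}]\quad\text{if }g_{i,j}\le m .
\]
Let $F_{i,j}$ be the event that the guess is wrong, and put $\beta_{i,j}=\max\{g_{i,j},m\}^{-2}\le1/4$. Apply \eqref{eq:gibbs} with weight $1-\beta_{i,j}$ on the guess and weight $\beta_{i,j}/D$ on each other possible value. As $m\ge D$, this gives
\begin{equation}\label{eq:three}
\begin{aligned}
 H(K_{i,j+1}\mid\cG_j,T)\le{}&2\,\E[\beta_{i,j}]+3\,\E\big[\mathbf 1_{F_{i,j}\cap\{g_{i,j}>m\}}\log g_{i,j}\big]\\
 &+3\,\Prob\big(F_{i,j}\cap\{g_{i,j}\le m\}\big)\log m .
\end{aligned}
\end{equation}
We fix $i$ and show that each of the three terms sums over $0\le j<n$ to at most $C\eps\cE$.

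For the first term we use $g_{i,j}\ge d_{i,j}$, \eqref{eq:exit} and $\cE\ge n^{-1/2}$. For large $n$ they give
\[
 \E[\beta_{i,j}]\le\frac{C\cE}n\sum_{b\ge0}\max\{b,m\}^{-2}+n^{-2}
 \le\Big(\frac Cm+n^{-1/2}\Big)\frac\cE n\le C\eps\,\frac\cE n .
\]

For the second term, \eqref{eq:default} shows that $z_{i,j}$ deviates on the event $F_{i,j}\cap\{g_{i,j}>m\}$. By Lemma~\ref{lem:deviations} and \eqref{eq:spread}, the sum over $j$ is therefore at most
\[
 3\eps\sum_{j=0}^{2n-1}\Prob(|z_{i,j}|_*>\rho)\le C\eps\cE .
\]

For the third term, the event $F_{i,j}\cap\{g_{i,j}\le m\}$ implies that $d_{i,j}\le m$ and $\|\theta z_{i,j}+\tau\|\le\theta\Delta_{i,j}$. Given $z_{i,j}$ and $\Delta_{i,j}$, the latter inequality has probability at most $4\theta\Delta_{i,j}$, because $\tau$ is uniform on an interval of length $1/2$. By independence and \eqref{eq:exit}, the third term is at most
\[
 12\theta\,\E[\Delta_{i,j}]\,\Prob(d_{i,j}\le m)\log m\le C\eta m(\log m)\frac\cE n\le C\eps\,\frac\cE n .
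\]

Thus \eqref{eq:chain} and \eqref{eq:three} give $H(\mathbf K\mid\cG_0,T)\le C\eps L\cE$. Inserting this and \eqref{eq:step1} into \eqref{eq:split} and dividing by $L$ proves the proposition.
\end{proof}

\section{Bernoulli convolutions: Proofs of Theorems~\ref{thm:bernoulli} and~\ref{thm:mahler}}

\subsection{Parameters without exact overlaps}

To get explicit exponents we use the standard device of splitting the series along residue classes.

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Suppose that $\nu$ has a density $f\in L^2$. By \eqref{eq:refinement} with $n=1$ we have $\sum_ip_i^2\le\lambda$. If equality holds, then the $k$ terms in \eqref{eq:refinement} are orthogonal. So $\{f>0\}$ is, up to null sets, a disjoint union of $k$ copies of itself scaled by $\lambda$. This forces $k\lambda=1$, which was excluded.

Conversely, suppose that $\sum_ip_i^2<\lambda$, so that $h_2>\chi$. Let $s>2\chi/h_2$ and choose integers $1\le l\le r$ with $\chi/h_2<l/r<s/2$. For $b\in\Z/r\Z$ let $\nu^{(b)}$ be the law of $\sum\zeta_j\lambda^j$, summed over those $j\ge0$ that are congruent to one of $b,\ldots,b+l-1$ modulo $r$. This is a self-similar measure with ratio $\lambda^r$ and algebraic digits. As there are no exact overlaps, its collision entropy is $lh_2>r\chi$. By Theorem~\ref{thm:main} its Fourier transform is in $L^2$. Since $|\widehat\nu|^l=\prod_b|\widehat{\nu^{(b)}}|$, H\"older's inequality gives
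\[
 \int_\R|\widehat\nu|^{2l/r}\le\prod_b\Big(\int_\R|\widehat{\nu^{(b)}}|^2\Big)^{1/r}<\infty .
\]
As $|\widehat\nu|\le1$, it follows that $\widehat\nu\in L^s\cap L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
The hypothesis says that there are no exact overlaps, and $\sum_ip_i^2=1/2<\lambda$. So Corollary~\ref{cor:free} applies with $h_2=\log2$. If $\lambda>1/\sqrt2$ we may take $s=1$, and Fourier inversion gives a continuous density.
\end{proof}

\subsection{Collision entropy and Mahler measure}

Breuillard and Varj\'u \cite[Theorem~5]{BV20} bound the Shannon entropy rate of $\nu_\lambda$ from below in terms of $M_\lambda$, using Gaussian smoothing. We need a bound of this kind for the smaller quantity $h_2$, and we obtain it by comparison with a discrete Gaussian.

\begin{lemma}[Lower bound for the collision entropy]\label{lem:mahler}
For algebraic $\lambda\in(0,1)$, the Bernoulli convolution $\nu_\lambda$ satisfies $h_2\ge\frac34\log\min\{M_\lambda,2\}$.
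\end{lemma}

\begin{proof}
For $x>0$ let $\vartheta(x)=\sum_{b\in\Z}e^{-x^2b^2}$. By Poisson summation,
\begin{equation}\label{eq:poisson}
 x\vartheta(x)=\sqrt\pi\,\vartheta(\pi/x)\qquad\text{and}\qquad\sum_{b\in\Z}e^{-x^2(b+y)^2}\le\vartheta(x)\quad(y\in\R).
\end{equation}
Let $\gamma_0,\gamma_1,\ldots$ be independent with $\Prob(\gamma_j=b)=e^{-b^2}/\vartheta(1)$ for $b\in\Z$. The function $x\vartheta(x)$ is increasing by \eqref{eq:poisson}, and differentiating it at $x=1$ gives $\E[\gamma_0^2]\le1/2$. As $|\sin(\pi bt)|\le|b\sin(\pi t)|$,
\[
 \E[e^{2\pi it\gamma_0}]=1-2\,\E[\sin^2(\pi t\gamma_0)]\ge\cos^2(\pi t).
\]
The right-hand side is the Fourier transform of the law of half the difference of two independent signs. The mass of a probability measure at $0$ is the mean value of its Fourier transform. Therefore
\[
 Q_n\le\Prob\Big(\sum_{j<n}\gamma_j\lambda^j=0\Big)=\vartheta(1)^{-n}\sum_Fe^{-|F|^2}.
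\]
Here $F$ runs over the integer polynomials of degree less than $n$ that vanish at $\lambda$, and $|F|$ is the Euclidean norm of the coefficient vector.

These polynomials form a lattice with basis $z^jP$, $0\le j<n-d_\lambda$, where $P$ is the minimal polynomial of $\lambda$ over $\Z$. Each Gram--Schmidt vector $P_j^*$ of this basis is the product of $P$ and a monic real polynomial. Its Mahler measure is thus at least $M_\lambda$, and Landau's inequality gives $|P_j^*|\ge M_\lambda$. For $F=\sum_jb_jz^jP$ we have $|F|^2=\sum_j|P_j^*|^2(b_j+y_j)^2$, where $y_j$ depends only on the $b_i$ with $i>j$. Summing over $b_0,b_1,\ldots$ in this order and using \eqref{eq:poisson}, we get $\sum_Fe^{-|F|^2}\le\vartheta(M_\lambda)^{n}$. With $u=\log\min\{M_\lambda,2\}$ it follows that
\[
 h_2\ge\log\frac{\vartheta(1)}{\vartheta(e^u)}=u-\log\varphi(u),\qquad\text{where }\varphi(u)=\frac{\vartheta(\pi e^{-u})}{\vartheta(\pi)} .
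\]

Each nonconstant term of $\vartheta(\pi e^{-u})$ has the form $e^{-y}$ with $y=b^2\pi^2e^{-2u}$, and its second derivative in $u$ is $4y(y-1)e^{-y}$. On $[0,\log2]$ we have $y>1$, so $\varphi$ is convex there. Moreover $\varphi(0)=1$ and
\[
 \varphi(\log2)\le\vartheta(\pi/2)<1.17<1+\tfrac14\log2 .
\]
Hence $\log\varphi(u)\le\log(1+u/4)\le u/4$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mahler}]
If $\lambda>\min\{M_\lambda,2\}^{-3/4}$, then $h_2>\chi$ by Lemma~\ref{lem:mahler}, and Theorem~\ref{thm:main} gives a density in $L^2$.

Now let $\lambda>\min\{M_\lambda,2\}^{-3/8}$. The logarithmic height of $\lambda^2$ is twice that of $\lambda$, and its degree is at least $d_\lambda/2$. So $M_{\lambda^2}\ge M_\lambda$, and the first assertion applies to $\lambda^2$. By Cauchy--Schwarz, $\widehat{\nu_\lambda}(\xi)=\widehat{\nu_{\lambda^2}}(\xi)\,\widehat{\nu_{\lambda^2}}(\lambda\xi)$ is integrable. Hence $\nu_\lambda$ has a continuous density.
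\end{proof}

\end{document}
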